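\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks]{hyperref}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defn}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Contraction by powers of the $k$th mean curvature]{Type I contraction of convex hypersurfaces by powers of the $k$th mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

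\begin{abstract}
We study closed strictly convex hypersurfaces of $\R^{n+1}$ contracting by a power $E_k^\alpha$ of the $k$th mean curvature. For every $k$ and every $\alpha>1/k$, with no pinching or symmetry assumption, we show that the singularity is of type I and that the rescaled hypersurfaces stay uniformly smooth and uniformly convex. We deduce that axially symmetric hypersurfaces, and more generally those of cohomogeneity one, contract to round points for every $\alpha>1/k$. The main tool is a weighted upper bound for the largest principal radius. Together with area measures and Alexandrov reflection, it rules out degenerate Hausdorff limits.
\end{abstract}

\maketitle

\section{Introduction}
Let $M_0=X_0(M^n)$, $n\geq2$, be a smooth closed hypersurface of $\R^{n+1}$ which is strictly convex, meaning that its principal curvatures $\kappa_i$ are positive. Given $1\leq k\leq n$ and $\alpha>0$, we deform $M_0$ by
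\begin{equation}\label{flow}
\left\{\begin{aligned}
\frac{\partial}{\partial t}X(x,t)&=-E_k^\alpha(x,t)\,\nu(x,t),\\
X(\cdot,0)&=X_0(\cdot).
\end{aligned}\right.
\end{equation}
Here $\nu$ is the outer unit normal and $E_k=\binom nk^{-1}\sigma_k(\kappa)$. The speed is homogeneous of degree $p=k\alpha$. By Andrews, McCoy and Zheng \cite[\S6]{AMZ}, the solution $M_t=\partial\Omega_t$ is smooth and strictly convex on a finite interval $[0,T)$, and shrinks to a point $q$ as $t\to T$. The sphere which disappears at the same time has radius
\[
\varrho(t)=\big((p+1)(T-t)\big)^{\frac1{p+1}}.
\]

We use the following terminology.
\begin{defn}$\ $
\begin{enumerate}
\item The solution is of type I if $\varrho(t)\max_{M_t}\kappa_i$ is bounded for all $i$.
\item It contracts to a round point if $\widehat M_t=(M_t-q)/\varrho(t)$ converges smoothly to the unit sphere.
\item $M_0$ has cohomogeneity one if, after a translation, it is invariant under a closed connected subgroup of $SO(n+1)$ whose principal orbits in $\Sp^n$ have dimension $n-1$. Examples are $SO(n)$, which gives the axially symmetric hypersurfaces, and $SO(l)\times SO(n+1-l)$.
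\end{enumerate}
\end{defn}

Our main result concerns arbitrary strictly convex initial data and all degrees $p>1$.
\begin{thm}\label{thmA}
Let $1\leq k\leq n$ and $\alpha>1/k$, and let $M_0$ be smooth, closed and strictly convex. Then the solution of \eqref{flow} is of type I. More precisely, there is $C=C(n,k,\alpha,M_0)$ such that
\begin{equation}\label{main}
C^{-1}\varrho(t)\leq\langle X-q,\nu\rangle\leq C\varrho(t),\qquad C^{-1}\leq\varrho(t)\kappa_i\leq C
\end{equation}
for all $i$ and all $t\in[0,T)$. The support functions of $\widehat M_t$ are bounded in $C^l(\Sp^n)$ for every $l$.
\end{thm}

With these estimates we determine the limiting shape in the symmetric case, again for all $p>1$.
\begin{thm}\label{thmB}
If in addition $M_0$ has cohomogeneity one, in particular if it is axially symmetric, then $M_t$ contracts to a round point. The convergence is exponential in $\tau=-\log\varrho(t)$.
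\end{thm}

For $\alpha=1/k$, every strictly convex hypersurface contracts to a round point. This is due to Huisken \cite{Hui} for $k=1$, Chow \cite{Chow} for $k=n$ and Andrews \cite{And07} in general. The proofs rest on the preservation of curvature pinching, which can fail for $p>1$ \cite{And10}. For powers of the Gauss curvature the problem was nevertheless solved, after Andrews' proof of Firey's conjecture \cite{And99}, in two steps. Guan and Ni \cite{GN} and Andrews, Guan and Ni \cite{AGN} used an entropy to obtain uniform estimates and convergence to a self-similar solution. Brendle, Choi and Daskalopoulos \cite{BCD} then showed that this solution is a sphere. These results contain the case $k=n$ of our theorems.

For $k\leq n-1$ and $\alpha>1/k$, Gao, Li and Ma \cite{GLM} carried out the second step. The behaviour of the flow itself is much less understood. Round limits were obtained for sufficiently pinched data by Schulze \cite{Sch}, Alessandroni and Sinestrari \cite{AS}, and Andrews and McCoy \cite{AM}. Without pinching, Schulze and Schn\"urer \cite[Appendix]{Sch} treated $n=2$, $k=1$, $\alpha\leq5$. Li, Wang and Wu \cite{LWW} raised the question of convergence without pinching. They answered it for axially symmetric hypersurfaces when $\alpha$ lies in a bounded interval $[1/k,c(n,k)]$; for example $c(4,1)=2.93\ldots$. Very recently Luo, Wei, Zhang and Zhou \cite{LWZZ} used an entropy to prove convergence for all strictly convex data when $\alpha=1$ and $2\leq k\leq n-1$.

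For general exponents, we know of no published bound even for the diameter of $\widehat M_t$. Cylinders shrink homothetically when $k<n$, and there are ancient solutions of unbounded eccentricity \cite{RS}, so degeneration is a real possibility. Theorem \ref{thmA} excludes it for all $k$ and $\alpha>1/k$. Theorem \ref{thmB} removes the upper restriction on $\alpha$ from the Euclidean theorem of \cite{LWW}, and so settles the axially symmetric case.

Our method comes from the work of Wei, Yang and Zhou \cite{WYZ} on a volume preserving Gauss curvature flow in hyperbolic space. They bound the largest principal radius $\fb$ through the function $\log\fb+A\rho$, in which the convexity of the ambient distance $\rho$ supplies the good term. Their bound degenerates with time. They make it uniform afterwards, by identifying a Hausdorff limit through its curvature measures and fixing its centre by reflection. We follow this order of argument, with the function
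\begin{equation}\label{Qintro}
Q=\log\fb+\Phi(X)+\log\Psi+\delta\log\frac{\Psi}{g}.
\end{equation}
Here $\Phi$ is a convex function on $\R^{n+1}$, and $\Psi$ measures how far the supporting hyperplane has recently moved. It serves as a cutoff, as in Pogorelov's interior estimate \cite{Pog}. The quotient $\Psi/g$ is a version of Tso's function \cite{Tso}. Products of the speed with principal radii were used earlier in \cite{Sch,BCD,GLM,LWW}.

Unlike in \cite{WYZ}, no monotone quermassintegral is available. We look instead at times when the shape is nearly the worst so far, and normalize by linear maps, as is customary for the Monge--Amp\`ere equation \cite{Caf}. The area measure of the limit shows that its thin cross-sections do not move. This leaves only a thin cone shrinking towards its vertex, which we exclude by the reflection principle of Chow and Gulliver \cite{CG}. A reflection is also used in \cite{GN,AGN}, to locate the entropy point. For Theorem \ref{thmB} we add an argument of Matano \cite{Mat} and the classification in \cite{GLM}.

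\begin{rem}$\ $
\begin{enumerate}
\item In Theorem \ref{thmA}, the assumption $p>1$ allows us to choose an exponent $\gamma$ with $\frac1{p+1}<\gamma<\frac12$.
\item We do not prove that the limit is round in the absence of symmetry. Theorem \ref{thmA} reduces that question to whether an ancient solution satisfying \eqref{main} must be a shrinking sphere.
\end{enumerate}
\end{rem}

Section \ref{sec2} contains notation and evolution equations. In \S\ref{sec3} we estimate the speed and analyze \eqref{Qintro}. The Hausdorff limits are studied in \S\ref{sec4}, and both theorems are proved in \S\ref{sec5}.

\section{Preliminaries}\label{sec2}
From now on $p=k\alpha>1$ and $F=E_k^\alpha$. Positive constants $c,C$ may depend on $n,k,\alpha,M_0$ and may change from line to line.

\subsection{Support function}
Let $u$ be the support function of a smooth strictly convex body, extended to $\R^{n+1}$ with homogeneity one. We write $D$ and $\nabla$ for the derivatives on $\R^{n+1}$ and $\Sp^n$. The boundary point with normal $z$ is $X=Du=uz+\nabla u$. The tensor $r=r[u]$, $r_{ij}=\nabla_i\nabla_ju+u\delta_{ij}$, is Codazzi, and $\nabla_iX=r_{ij}e_j$. Its eigenvalues are the principal radii $r_i=1/\kappa_i$, ordered as
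\[
\fb=r_1\geq\dots\geq r_n.
\]
We regard $F$ as a function of $r$, with second derivative $\ddot F$, and put $a^{ij}=-\partial F/\partial r_{ij}$. In an orthonormal frame $e_1,\dots,e_n$ diagonalizing $r$, we have $a^{ij}=a^i\delta_{ij}$ with $a^i>0$.

\begin{lem}\label{alg}
Let $B$ be symmetric and $\tilde r$ positive definite, and put $\tilde F=F(\tilde r)$.
\begin{enumerate}[\rm(i)]
\item $\sum_ia^ir_i=pF$ and $a^1r_1\leq\dots\leq a^nr_n\leq\alpha F$.
\item $a^{ij}\tilde r_{ij}\geq pF(F/\tilde F)^{1/p}$ and $\ddot F(B,B)\geq\frac{p+1}{p}(a^{ij}B_{ij})^2/F$.
\item $\ddot F(B,B)\geq(a^{ij}B_{ij})^2/F+r_1^{-1}\big(a^1B_{11}^2+2\sum_{i\geq2}a^iB_{1i}^2\big)$.
\item If $\pi$ is an orthogonal projection of $\R^{n+1}$ of rank $k+1$, then $\sum_ia^ir_i^2|\pi e_i|^2\geq c\,a^1r_1^2$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (i) follows from $a^ir_i=\alpha F\kappa_i\sigma_{k-1}(\kappa|i)/\sigma_k$. The function $F^{-1/p}=(E_n(r)/E_{n-k}(r))^{1/k}$ is concave and homogeneous of degree one (see \cite[\S2]{And07}), which gives (ii).

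For (iii) we use the formula \cite[Theorem 5.1]{And07}
\[
\ddot F(B,B)=\sum_{i,j}\frac{\partial^2F}{\partial r_i\partial r_j}B_{ii}B_{jj}+2\sum_{i<j}\frac{a^j-a^i}{r_i-r_j}B_{ij}^2,
\]
assuming by continuity that the radii are distinct. Since $E_k$ is a sum of monomials, $\log F$ is convex in $(\log r_1,\dots,\log r_n)$. So the first sum is at least $(a^{ij}B_{ij})^2/F+\sum_ia^iB_{ii}^2/r_i$. By (i), the quotient in the second sum is at least $a^j/r_i$.

If $i\leq n-k+1$, then $\sigma_{k-1}(\kappa|i)$ contains the product of the $k-1$ largest curvatures, so $a^ir_i^2\geq c\,a^1r_1^2$. Since $\ker\pi$ has dimension $n-k$, we have $\sum_{i\leq n-k+1}|\pi e_i|^2\geq1$. This proves (iv).
\end{proof}

Suppose that $\xi_1,\dots,\xi_k$ are orthonormal, that $|z|\leq2$, and that $z$ has distance at least $1$ from their span. Their projections to $z^\perp$ have Gram determinant at least $1/4$. Hadamard's inequality and the interlacing of eigenvalues therefore give
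\begin{equation}\label{had}
\prod_{i=1}^kD^2u(z)(\xi_i,\xi_i)\geq\det\big(D^2u(z)(\xi_i,\xi_l)\big)\geq\frac{c}{E_k(z/|z|)}.
\end{equation}

\subsection{Evolution equations}
The flow \eqref{flow} is equivalent to $u_t=-F(r[u])$ on $\Sp^n$. Put
\[
\cP=\partial_t-a^{ij}\nabla_i\nabla_j,\qquad \cT=\sum_ia^i,\qquad \cL=\cP-\cT.
\]
The operator $\cL$ annihilates linear functions of $z$. By Lemma \ref{alg}(i) and the Codazzi property,
\begin{equation}\label{evol}
\cL u=-(p+1)F,\qquad \cL F=0,\qquad \cL F_t=\ddot F(r_t,r_t),\qquad \cP X=(p-1)Fz.
\end{equation}

\begin{lem}\label{lemb}
At a point where $r$ is diagonal and $r_{11}=\fb$,
\[
\cP\log r_{11}\leq\frac{(p-1)F}{\fb}-\cT-\frac{(\nabla_1F)^2}{F\fb}-\sum_{i\geq2}a^i(\nabla_i\log r_{11})^2.
\]
\end{lem}
\begin{proof}
Differentiate the equation twice and use $\nabla_1\nabla_1r_{ii}=\nabla_i\nabla_ir_{11}+r_i-r_1$. This gives
\[
\cP r_{11}=(p-1)F-\cT r_1-\ddot F(\nabla_1r,\nabla_1r).
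\]
Now apply Lemma \ref{alg}(iii) to $B=\nabla_1r$, for which $B_{1i}=\nabla_ir_{11}$.
\end{proof}

\subsection{Area measures}
For a convex body $K\subset\R^{n+1}$ with interior points and a Borel set $\cV\subset\Sp^n$, let $S(K,\cV)$ be the area of the set of boundary points having an outer normal in $\cV$. The measure $S(K,\cdot)$ is weakly continuous under Hausdorff convergence \cite[\S4.2]{Schn}. If $h_K$ denotes the support function of $K$, then
\begin{equation}\label{mink}
K\subset K'\ \text{ and }\ h_{K'}=h_K\ \ S(K,\cdot)\text{-a.e.}\quad\Longrightarrow\quad K'=K.
\end{equation}
Indeed, the mixed volume $V(K,\dots,K,K')$ then equals $|K|$, and Minkowski's inequality \cite[\S7.2]{Schn} gives $|K'|\leq|K|$.

\section{A priori estimates}\label{sec3}
We place the origin at $q$, so that $u>0$ and $u\to0$ as $t\to T$. Write $d(t)=\diam\Omega_t$. By comparison with spheres, $\varrho(t)\leq d(t)$, and the inradius of $\Omega_t$ is at most $\varrho(t)$. Fix
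\[
\frac1{p+1}<\gamma<\frac12,\qquad \eta=\frac{1-2\gamma}{6}.
\]

\subsection{$C^0$ and speed estimates}
By \eqref{evol} and Lemma \ref{alg}(ii), the function $Z=tF_t+\frac p{p+1}F$ satisfies $\cL Z\geq\frac{p+1}{p}(F_t/F)Z$. Hence $Z>0$, which is Andrews' Harnack inequality \cite{And94}. In particular $tF(z,t)$ is nondecreasing in $t$. Since $u(z,t)=\int_t^TF$, we obtain
\begin{equation}\label{speed}
(T-t)F(z,t)\leq2u(z,t),\qquad u(z,t)\leq4\,\frac{T-t}{T-t'}\,u(z,t')
\end{equation}
for $T/2\leq t\leq t'<T$.

Let $\tilde t=t-\eta(T-t)$. Fix $t_*<T$ such that $\tilde t\geq T/2$ and $t\leq(1+\eta)\tilde t$ for all $t\geq t_*$. For these times define
\[
w(z,t)=u(z,\tilde t)-u(z,t),\qquad
\Psi=\begin{cases}\dfrac{w}{\eta(1+\eta)},&\alpha>1/2,\\[8pt](T-t)F,&\alpha\leq1/2.\end{cases}
\]

\begin{lem}\label{lemPsi}
For $t\geq t_*$,
\[
\frac{w}{2\eta}\leq\Psi\leq(T-t)F\leq2u,\qquad \cL\Psi\leq-(1-2\eta)F.
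\]
If $\alpha>1/2$, then also $|\nabla\Psi|\leq d(\tilde t)/\eta$.
\end{lem}
\begin{proof}
The monotonicity of $tF$ gives $w\leq\eta(1+\eta)(T-t)F$, and hence the first chain of inequalities. The gradient bound holds because $|\nabla w|\leq|X(z,\tilde t)-X(z,t)|$. If $\alpha\leq1/2$, then $\cL\Psi=-F$.

For the other case, let $\tilde r$ and $\tilde F$ be evaluated at $(z,\tilde t)$ and put $y=\tilde F/F$. By Lemma \ref{alg}(ii) and $p(y^{-1/p}-1)\geq-\log y$,
\[
\cL w=-(1+\eta)\tilde F-a^{ij}\tilde r_{ij}+(p+1)F\leq\big(1-(1+\eta)y+\log y\big)F\leq-F\log(1+\eta).
\]
Finally $\log(1+\eta)\geq\eta/(1+\eta)$ and $(1+\eta)^{-2}\geq1-2\eta$.
\end{proof}

\subsection{The auxiliary function}
The following computation will be used twice.

\begin{lem}\label{master}
Let $t_*\leq t_0<t_1<T$ and $\delta,\mu\in[0,1]$. Let $g(z,t)>0$ and $\Phi(x,t)$ be smooth, with $\Phi\equiv0$ if $\alpha\leq1/2$. Suppose that
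\[
Q=\log\fb+\Phi(X,t)+(1+\delta)\log\Psi-\delta\log g-\mu\log(T-t)
\]
attains its maximum over $\Sp^n\times[t_0,t_1]$ at a point with $t>t_0$. At that point
\begin{equation}\label{mastereq}
(1-2\eta-\mu)\frac F\Psi+\delta\frac{\cL g}{g}\leq\frac{pF}{\fb}+\cR,
\end{equation}
where $\cR=0$ if $\alpha\leq1/2$, and otherwise $\cR=\cR_1+\cR_2$ with
\begin{align*}
\cR_1&=\partial_t\Phi+pF|D\Phi|\Big(1+4\frac{|\nabla\Psi|}{\Psi}+2\frac{|\nabla g|}{g}\Big),\\
\cR_2&=2a^1\frac{|\nabla\Psi|^2}{\Psi^2}-\sum_ia^ir_i^2D^2\Phi(e_i,e_i).
\end{align*}
\end{lem}
\begin{proof}
Diagonalize $r$ at the point, and extend $e_1$ by parallel transport along radial geodesics. Replacing $\fb$ by $r_{11}\leq\fb$ gives a smooth function with the same maximum, still denoted by $Q$. Thus $\nabla Q=0$ and $\cP Q\geq0$. Put $\xi=\nabla\log\Psi$, $\chi=\nabla\log g$ and $\Phi_i=r_i\langle D\Phi,e_i\rangle$. By \eqref{evol} and Lemma \ref{lemb}, the terms containing $\cT$ cancel, and
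\begin{align*}
0\leq{}&\frac{(p-1)F}{\fb}+(1+\delta)\frac{\cL\Psi}{\Psi}-\delta\frac{\cL g}{g}+\frac{\mu}{T-t}\\
&+\partial_t\Phi+(p-1)F\langle D\Phi,z\rangle-\sum_ia^ir_i^2D^2\Phi(e_i,e_i)\\
&+2a^1\xi_1^2-\frac{(\nabla_1F)^2}{F\fb}\\
&+\sum_{i\geq2}a^i\Big[(1+\delta)\xi_i^2-\delta\chi_i^2-\big((1+\delta)\xi_i-\delta\chi_i+\Phi_i\big)^2\Big].
\end{align*}
In the first line we use Lemma \ref{lemPsi}, including $1/(T-t)\leq F/\Psi$. If $\alpha\leq1/2$, the third line is nonpositive, because $\xi=\nabla\log F$ and $a^1\fb\leq\alpha F$. Since
\[
(1+\delta)\xi_i^2-\delta\chi_i^2-\big((1+\delta)\xi_i-\delta\chi_i\big)^2=-\delta(1+\delta)(\xi_i-\chi_i)^2
\]
and $\sum a^ir_i=pF$, the last line is at most $pF|D\Phi|(4|\xi|+2|\chi|)$.
\end{proof}

\subsection{Lower bound of principal curvatures}
Our first bound degenerates where $\Psi$ is small.

\begin{prop}\label{global}
Let $t_*<t_1<T$, and suppose that $d(t)\leq\Lambda(T-t)^\gamma$ on $[T/2,t_1]$. Then
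\[
\Psi\fb\leq C\Lambda^2(T-t)^{2\gamma}\qquad\text{on }\Sp^n\times[t_*,t_1],
\]
with $C$ independent of $\Lambda$ and $t_1$.
\end{prop}
\begin{proof}
Let $R(t)=2\Lambda(T-t)^\gamma\geq d(\tilde t)$ and $W=\Psi\fb/R^2$. Then $|X|\leq R$ and $\Psi\leq R/\eta$. Apply Lemma \ref{master} on $[t_*,t_1]$ with $\delta=0$, $g=1$, $\mu=2\gamma$ and, if $\alpha>1/2$,
\[
\Phi=\frac{\epsilon|x|^2}{2R^2},\qquad \epsilon=\frac{\eta^2}{6p}.
\]
Up to an additive constant $Q=\log W+\Phi$, and $0\leq\Phi(X,t)\leq1$. So it suffices to bound $W$ at the maximum point of $Q$.

If the maximum occurs at $t_*$, the bound follows from $R(t_*)\geq d(t_*)$. Otherwise \eqref{mastereq} holds, with left side $4\eta F/\Psi$. We have $pF/\fb\leq p\eta^{-2}W^{-1}F/\Psi$. When $\alpha>1/2$, we also have
\[
\cR_1\leq\Big(\epsilon+\frac{5p\epsilon}{\eta}\Big)\frac F\Psi\leq\eta\frac F\Psi,\qquad
\cR_2\leq\frac{a^1R^2}{\Psi^2}\Big(\frac2{\eta^2}-\epsilon W^2\Big).
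\]
Thus \eqref{mastereq} forces $W\leq C$.
\end{proof}

\section{Hausdorff convergence}\label{sec4}
We now study limits of $\Omega_t$ after linear normalization. Constants in this section may depend on the sequence of times, but not on its index $m$.

\subsection{Subsequential Hausdorff limits}
Put $\varepsilon=(\gamma-\frac1{p+1})/(n+1)$ and
\[
I(t)=\frac{d(t)}{\varrho(t)}\Big(\frac{d(t)^{n+1}}{|\Omega_t|}\Big)^{\varepsilon}\geq1.
\]
A sequence $t_m\to T$ is \emph{admissible} if $I(t)\leq CI(t_m)$ for all $m$ and all $t\leq t_m$. Fix such a sequence and write $T_m=T-t_m$. For $t=T-sT_m\in[0,t_m]$, admissibility says that
\begin{equation}\label{adm}
\Big(\frac{d(t)}{d(t_m)}\Big)^{1+(n+1)\varepsilon}\leq Cs^{\frac1{p+1}}\Big(\frac{|\Omega_t|}{|\Omega_{t_m}|}\Big)^{\varepsilon}.
\end{equation}

By John's theorem, after a rotation depending on $m$, there is a matrix $A=A_m=\mathrm{diag}(\ell_1,\dots,\ell_{n+1})$, $\ell_1\leq\dots\leq\ell_{n+1}$, such that
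\begin{equation}\label{john}
A^{-1}\Omega_{t_m}\ \text{contains a unit ball and lies in }B_C(0).
\end{equation}
Along a subsequence there is $j\in\{0,\dots,n\}$ such that $\ell_i/\ell_{n+1}$ tends to zero for $i\leq j$ and has a positive lower bound for $i>j$. Replacing $\ell_i$ by $\ell_{j+1}$ for $i>j$, we keep \eqref{john} and arrange that
\[
\ell_{j+1}=\dots=\ell_{n+1}=:L.
\]
Only these properties of $A$ will be used. We write $x=(x',x'')\in\R^j\times\R^{n+1-j}$, and $K''$ for the projection of a set $K$ to the second factor. Put
\[
\Pi=\ell_1\cdots\ell_k,\qquad \omega_m=\frac{T_m}{\Pi^\alpha L}.
\]

The bodies $K^m_s=A^{-1}\Omega_{T-sT_m}$ have support functions $h^m(\zeta,s)=u(A^{-1}\zeta,T-sT_m)$. By \eqref{speed}, these are locally uniformly bounded and Lipschitz for $s>0$. Along a subsequence they converge locally uniformly to the support functions $h(\cdot,s)$ of compact convex sets $K_s\ni0$. Since $tF$ is nondecreasing and $t_m\to T$, the function $h$ is nondecreasing and concave in $s$. Consequently, outside the open set
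\[
\cU=\{\zeta\in\Sp^n:\ h(\zeta,1+\eta)>h(\zeta,1)\}
\]
we have $h(\zeta,s)=h(\zeta,1)$ for all $s\geq1$. For $\cV\subset\Sp^n$, let $\cV_m=\{z\in\Sp^n:Az/|Az|\in\cV\}$.

\begin{lem}\label{basic}
For large $m$ the following hold.
\begin{enumerate}[\rm(i)]
\item $\diam K_s\geq s^{1/(p+1)}$ for $s\geq1$.
\item $\Psi\fb\leq Cs^{2\gamma}L^2$ at each time $T-sT_m\in[t_*,t_m]$.
\item If $\cV\Subset\cU$, then $T_mF\geq\Psi\geq c(\cV)|Az|$ on $\cV_m$ at time $t_m$.
\item If $\Sp^k$ is the unit sphere in the first $k+1$ coordinates, then
\[
T_m^{1/\alpha}\int_{\Sp^k}|Az|^{1-1/\alpha}\leq C\Pi\ell_{k+1}.
\]
In particular $\omega_m\leq C\ell_{k+1}/L$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\lambda=\diam K^m_s$. By \eqref{john}, $\Omega_{T-sT_m}$ lies in a translate of $\lambda\Omega_{t_m}$. The comparison principle and scaling give $sT_m\leq\lambda^{p+1}T_m$, proving (i).

By \eqref{speed}, the volume ratio in \eqref{adm} is at most $(4s)^{n+1}$ for $t\geq T/2$. Hence $d(t)\leq Cs^\gamma L$ on $[T/2,t_m]$, and (ii) follows from Proposition \ref{global}. Part (iii) follows from Lemma \ref{lemPsi} and the definition of $\cU$.

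For $z\in\Sp^k$, take an orthonormal basis of $T_z\Sp^k$ in \eqref{had}. The determinant there is the density of the area measure of the projection of $\Omega_{t_m}$ to $\R^{k+1}$. By \eqref{speed} and $u\leq C|Az|$, it is at least $c(T_m/|Az|)^{1/\alpha}$. The integral of $|Az|$ against this measure is a multiple of a mixed volume, and is at most $C\Pi\ell_{k+1}$ by monotonicity. This proves the first inequality in (iv). The second follows by restricting the integral to $\{|z_{k+1}|\geq1/2\}$.
\end{proof}

We may therefore assume that $\omega_m\to\omega\in[0,\infty)$. If $\omega>0$, then $j\leq k$.

\subsection{An improved curvature bound}
When $\omega=0$, the remaining terms in \eqref{Qintro} improve Lemma \ref{basic}(ii).

\begin{lem}\label{improve}
Suppose that $\omega=0$, and that $\alpha\leq1/2$ or $j\geq k+1$. Then for every $\cV\Subset\cU$,
\[
\sup_{z\in\cV_m}|Az|\,\fb(z,t_m)=o(L^2).
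\]
\end{lem}
\begin{proof}
\emph{Step 1: the function $g$.} Let $P_i$ be the projection onto the coordinates $i,\dots,n+1$, and put
\[
\beta(z)=\frac1{4k}\sum_{i=1}^k\big(\ell_i^2|P_iz|^2+\ell_1^2|z|^2\big)^{1/2}\leq\frac12|Az|.
\]
Each square root is the support function of an ellipsoid. At $z\in\Sp^n$, the Hessian of the $i$th one is at least $\ell_i$ on $z^\perp\cap\operatorname{range}P_i$, a space of dimension at least $n+1-i$. So the $i$th smallest eigenvalue of $r[\beta]$ is at least $\ell_i/4k$ for $i\leq k$, and $F(r[\beta])\leq C\Pi^{-\alpha}$.

By \eqref{john} there is a point $o$ with $o+AB_1(0)\subset\Omega_{t_m}$. For $t\in[t_*,t_m]$ set
\[
g=u-\langle o,z\rangle-\beta.
\]
Then $g\geq|Az|/2$ and $\Psi\leq2u\leq Cg$, while $g\leq C|Az|$ at time $t_m$. By \eqref{evol} and Lemma \ref{alg}(ii),
\begin{equation}\label{Lg}
\cL g\geq-(p+1)F+cF(F\Pi^\alpha)^{1/p}.
\end{equation}
Fix $\delta\in(0,1)$, independent of $m$, with $\delta(p+1)\Psi\leq\eta g$. By Lemma \ref{basic}(iii), it suffices to show that $\max\Psi\fb(\Psi/g)^\delta=o(L^2)$ at time $t_m$. Suppose instead that this maximum is at least $c_0L^2$ along a subsequence, where $c_0>0$.

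\emph{Step 2: the maximum point.} For $N>1$, consider the function $Q$ of Lemma \ref{master} on $[T-NT_m,t_m]$, with $\mu=2\gamma+\eta$. If $\alpha>1/2$, take
\[
\Phi=\epsilon\,\frac{x_1^2+\dots+x_{k+1}^2}{\ell_{k+1}L}.
\]
On this interval $|X_i|\leq CN\ell_i$ by \eqref{speed}. So when $\alpha>1/2$ we have $|D\Phi|\leq CN\epsilon/L$, and $\Psi$, $|\nabla\Psi|$, $|\nabla g|$ are at most $CNL$. We can thus fix $\epsilon=cN^{-2}$ so that $0\leq\Phi(X)\leq1$ and $\cR_1\leq\eta F/\Psi$.

By Lemma \ref{basic}(ii), $T_m^\mu e^Q\leq CN^{-\eta}L^2$ at the initial time, with $C$ independent of $N$. Fix $N$ with $CN^{-\eta}<c_0$; constants may now depend on $N$ and $c_0$. The maximum of $Q$ is attained at a later time, and there $T_m^\mu e^Q\geq c_0L^2$. Hence $\Psi\fb\geq cL^2$ at that point.

\emph{Step 3: the contradiction.} If $\alpha>1/2$, then $\ell_{k+1}=o(L)$ by hypothesis. Lemma \ref{alg}(iv) gives, for large $m$,
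\[
\cR_2\leq\frac{a^1}{\Psi^2}\Big(CL^2-\frac{c(\Psi\fb)^2}{\ell_{k+1}L}\Big)\leq0.
\]
So $\cR\leq\eta F/\Psi$ for all $\alpha$. Since $1-2\eta-\mu=3\eta$, \eqref{mastereq} and \eqref{Lg} yield
\[
\eta+c\,\frac\Psi g\,(F\Pi^\alpha)^{1/p}\leq\frac{p\Psi}{\fb}\leq C\frac{\Psi^2}{L^2}\leq C.
\]
The first term on the left shows that $\Psi\geq cL$. It follows that $\Psi/g\geq c$ and $F\geq\Psi/(NT_m)\geq cL/T_m$. Then $F\Pi^\alpha\geq c/\omega_m\to\infty$, so the second term is unbounded. This is a contradiction.
\end{proof}

\subsection{Area measure of the limit}
We show that the limit moves only through its projection to the long directions.

\begin{prop}\label{structure}
For all $s\geq1$,
\begin{equation}\label{prod}
K_1=K_s\cap(\R^j\times K_1'').
\end{equation}
Moreover, if $j<n$, then $\omega>0$ and $j\leq k$.
\end{prop}
\begin{proof}
We claim that
\begin{equation}\label{claim}
S(K_1,\cU\cap\{\zeta'\neq0\})=0,\qquad\text{and}\qquad S(K_1,\cU)=0\ \text{ if }\omega=0\text{ and }j<n.
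\end{equation}
The support functions of the two sides of \eqref{prod} agree outside $\cU$ and on $\{\zeta'=0\}$. So \eqref{prod} follows from \eqref{claim} and \eqref{mink}. If $\omega=0$ and $j<n$, the same argument gives $K_s=K_1$ for all $s\geq1$, contrary to Lemma \ref{basic}(i). It remains to prove \eqref{claim}.

\textbf{Case 1: $j\leq k$, and $\alpha>1/2$ or $\omega>0$.} For the integers $l\geq0$ with $\lambda_l:=2^{-l}L\geq\ell_1$, put
\[
\theta_l=\prod_{i=1}^{k+1}\min\{1,\lambda_l/\ell_i\},\qquad \fm_l=(\lambda_l/L)^{1-1/\alpha}\theta_l.
\]
We first show that
\begin{equation}\label{decay}
\fm_l\leq C2^{-cl}.
\end{equation}
Since $\ell_{k+1}=L$, we have $\theta_l\leq2^{-l}$, which proves \eqref{decay} when $\alpha>1/2$.

Let $\alpha\leq1/2$ and $\omega>0$. The set $\{z\in\Sp^k:|Az|\leq2\lambda_l\}$ contains all $z\in\Sp^k$ with $|z_i|\leq c\min\{1,\lambda_l/\ell_i\}$ for $i\geq2$. So it has measure at least $c\theta_l$. For fixed $z$, the sum of $\lambda_l^{1-1/\alpha}$ over those $l$ with $|Az|\leq2\lambda_l$ is at most $C|Az|^{1-1/\alpha}$. Lemma \ref{basic}(iv) now gives $\sum_l\fm_l\leq C\omega_m^{-1/\alpha}\leq C$. Hence either the range of $l$ is bounded, or $\fm_{l_0}\leq1/2$ for some $l_0\leq C$. In the second case $\fm_l\leq2^{-l/l_0}$ for $l\geq l_0$, because $\log\fm_l$ is concave in $l$ and $\fm_0=1$. This proves \eqref{decay}.

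Next, on $M_{t_m}$ we have
\begin{equation}\label{steiner}
\int_{\{|A\nu|\leq\lambda_l\}}E_k\,d\mu\leq CL^{n-k}\theta_l.
\end{equation}
To see this, let $Y=L^2/\lambda_l$, and consider the points $X+y\nu$ with $|A\nu|\leq\lambda_l$ and $0\leq y\leq Y$. By the local Steiner formula, their volume is at least $cY^{k+1}$ times the left side of \eqref{steiner}. They lie in the box $|x_i|\leq CY\min\{1,\lambda_l/\ell_i\}$, whose volume is $CY^{k+1}L^{n-k}\theta_l$.

Now let $\cV\Subset\cU$ be open. By Lemma \ref{basic}(iii), $1\leq C(T_m/|A\nu|)^{1/\alpha}E_k$ wherever $\nu\in\cV_m$. Also $\det A=\Pi L^{n+1-k}$. We split the integral below into the sets $\{\lambda_l/2<|A\nu|\leq\lambda_l\}$ and use \eqref{steiner} and \eqref{decay}:
\[
S(K^m_1,\cV)=\frac1{\det A}\int_{\{\nu\in\cV_m\}}|A\nu|\,d\mu
\leq C\omega_m^{1/\alpha}\sum_{\lambda_l\leq2\bar\lambda}\fm_l
\leq C\omega_m^{1/\alpha}(\bar\lambda/L)^c.
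\]
Here $\bar\lambda=\sup_{\cV_m}|Az|\leq L$. The right side tends to zero if $\omega=0$. It also does so if $\cV\Subset\{\zeta'\neq0\}$, since then $\bar\lambda\leq C\ell_j=o(L)$. Weak continuity of the area measure gives \eqref{claim}.

\textbf{Case 2: all other cases.} Now $\omega=0$ and Lemma \ref{improve} applies. For $l>j$ and $\zeta=Az/|Az|$,
\begin{equation}\label{hll}
\partial_l\partial_lh^m(\zeta,1)\leq L^{-2}|Az|\,\fb(z,t_m).
\end{equation}
This tends to zero locally uniformly on $\cU$. The Hessians of the convex functions $h^m(\cdot,1)$ are nonnegative and locally bounded in $L^1$. So $\partial_i\partial_lh^m\to0$ locally in $L^1$ on the cone over $\cU$, for every $i$, and $\partial_lh(\cdot,1)$ is locally constant there.

Therefore the boundary points of $K_1$ with a normal in $\cU$ lie in countably many subspaces $\{x''=\mathrm{const}\}$. If $j<n$, these have zero area. If $j=n$, almost every such point has a unique normal, and it satisfies $\zeta'=0$. This proves \eqref{claim}.
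\end{proof}

\subsection{Position of the final point}
Alexandrov reflection enters through the following inequality. Recall that the origin is the final point $q$.

\begin{lem}\label{reflect}
For every unit vector $e$ and every $t<T$,
\[
u(e,t)+\max_{z\in\Sp^n,\ z\perp e}\langle X(z,t),e\rangle\geq0.
\]
\end{lem}
\begin{proof}
Denote the left side by $b$. For a unit vector $z\perp e$ and $y\geq0$, convexity gives, at time $t$,
\[
u(z+ye)\leq u(z)+yu(e),\qquad u(z-ye)\geq u(z)-y\langle X(z),e\rangle.
\]
Hence $u(z)\leq u(z^*)+b\langle z,e\rangle$ on the hemisphere $\langle z,e\rangle\geq0$, where $z^*$ is the reflection of $z$ in $e^\perp$. Both sides evolve by the flow, and they agree on the equator. By the comparison principle the inequality persists up to time $T$. Since $u\to0$, we get $b\geq0$.
\end{proof}

\begin{prop}\label{centre}
Suppose that $K_s$ has interior points for every $s>0$, and that $\diam K_s\to0$ as $s\to0$. Then $j=0$, and the origin is an interior point of $K_1$.
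\end{prop}
\begin{proof}
Fix $s\in(0,1)$. Since $K_s$ has interior points, $I(t)$ is comparable to $I(t_m)$ on $[t_m,T-sT_m]$. So the sequence $T-sT_m$ is admissible, and it satisfies \eqref{john} with a fixed multiple of $A$. Thus Lemma \ref{basic} applies at these times, and Proposition \ref{structure} gives
\begin{equation}\label{prod2}
K_s=K_1\cap(\R^j\times K_s''),\qquad 0<s<1.
\end{equation}
It is enough to prove that $0\in\operatorname{int}K_1''$. For then the $j$-dimensional set $K_1\cap(\R^j\times\{0\})$ lies in every $K_s$, which forces $j=0$.

Suppose that $0\in\partial K_1''$. The convex hull of the outer unit normals of $K_1''$ at $0$ does not contain the origin. Normalize its shortest element to a unit vector $e\in\R^{n+1-j}$. Then $e$ is an outer normal at $0$, and it has positive inner product with all the others. Hence $h(e,s)=0$ for $s\leq1$, and small positive multiples of $-e$ are interior to $K_1''$. Choose $v$ such that $-v\in\operatorname{int}K_1$ and $v''$ is a positive multiple of $e$. We fix $s>0$ so small that
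\begin{equation}\label{smalls}
K_s-v\subset\operatorname{int}K_1,\qquad h(\nu_0,s)<h(\nu_0,1)\ \text{ for all unit }\nu_0\in\R^{n+1-j},\ \nu_0\perp e.
\end{equation}

\emph{Step 1: reflection produces a corner.} Apply Lemma \ref{reflect} at time $T-sT_m$ to the vector $Av/|Av|$, which converges to $e$. Note that $z\perp Av$ if and only if $Az\perp v$. Dividing by $L$ and letting $m\to\infty$, we find $y\in\partial K_s$ which has an outer normal orthogonal to $v$ and satisfies $\langle y'',e\rangle\geq-h(e,s)=0$. So $e$ is an outer normal of $K_s''$ at $y''$.

For $0<\lambda\leq1$, the point $y-\lambda v$ lies in a supporting hyperplane of $K_s$, and it is interior to $K_1$ by \eqref{smalls}. By \eqref{prod2}, $y''-\lambda v''$ is not interior to $K_s''$. Hence $K_s''$ has an outer unit normal $\nu_0$ at $y''$ with $\langle\nu_0,e\rangle\leq0$. We have $\nu_0\neq-e$, because $K_s''$ has interior points. In particular $j<n$, so Proposition \ref{structure} gives $j\leq k$ and $T_m\geq c\Pi^\alpha L$. Since the normal cone is convex, we may take $\nu_0\perp e$. Then
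\begin{equation}\label{linear}
\lambda\longmapsto h(\nu_0+\lambda e,s)\quad\text{is affine on }[0,\infty).
\end{equation}

In the last two steps, $u$ is evaluated at time $T-sT_m$, and $x'$ ranges over the cube $[-1/n,1/n]^j$. Since $|\partial_iu|=|X_i|\leq C\ell_i$, the integral of $\partial_i\partial_iu$ along any segment in the $i$th direction is at most $C\ell_i$.

\emph{Step 2: the case $j=k$.} There is a point $z=e+x'$ at which $\prod_{i\leq k}\partial_i\partial_iu\leq C\Pi$. On the other hand $u(z)/L\to h(e,s)=0$. By \eqref{had} and \eqref{speed}, the same product is at least
\[
c\,(T_m/u(z))^{1/\alpha}\geq c\,\Pi\,(L/u(z))^{1/\alpha}.
\]
This is a contradiction for large $m$.

\emph{Step 3: the case $j<k$.} Consider the box of points $z=\nu_0+\lambda e+x'$ with $\lambda\in[\lambda_0,2\lambda_0]$, for a small fixed $\lambda_0>0$. On it $Az/L\to\nu_0+\lambda e$ uniformly. By \eqref{smalls} and Lemma \ref{basic}(ii),(iii), we have $\fb\leq CL$ in these directions.

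The functions $u/L$ are convex in $\lambda$, and converge uniformly to the affine function \eqref{linear} for $\lambda\in[0,3\lambda_0]$. So the integral of $D^2u(e,e)$ over the box is $o(L)$. Consequently the box contains a point where
\[
\partial_i\partial_iu\leq C\ell_i\quad(i\leq j),\qquad D^2u(e,e)=o(L).
\]
Apply \eqref{had} there to the first $j$ coordinate vectors, to $e$, and to $k-1-j$ further orthonormal vectors of $\R^{n+1-j}$ orthogonal to $e$ and $\nu_0$. The left side is $o(\ell_1\cdots\ell_jL^{k-j})=o(\Pi)$. By \eqref{speed}, the right side is at least $c(T_m/L)^{1/\alpha}\geq c\Pi$. This contradiction completes the proof.
\end{proof}

\section{Uniform estimates and smooth convergence}\label{sec5}

\subsection{Proof of Theorem \ref{thmA}}
\begin{lem}\label{C0}
There is $C$ such that $C^{-1}\varrho(t)\leq u(z,t)\leq C\varrho(t)$ on $\Sp^n\times[0,T)$.
\end{lem}
\begin{proof}
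We first show that $I$ is bounded. Otherwise there are times $t_m\to T$ with $I(t_m)=\max_{[0,t_m]}I\to\infty$. This sequence is admissible. It has $j\geq1$, since $j=0$ would give $d(t_m)\leq CL\leq C\varrho(t_m)$ and $|\Omega_{t_m}|\geq cL^{n+1}$.

Let $s\geq1$, and let $o$ be the centre of a unit ball in $K_1$. For $x\in K_s$, the point $o+(x-o)/\diam K_s''$ belongs to $K_s$ and projects into $K_1''$. By \eqref{prod} it belongs to $K_1$. Hence $\diam K_s\leq C\diam K_s''$. Since $d(T-sT_m)\geq L\diam(K^m_s)''$, letting $m\to\infty$ in \eqref{adm} gives
\[
(\diam K_s)^{1+(n+1)\varepsilon}\leq Cs^{\frac1{p+1}}|K_s|^\varepsilon.
\]
Together with $|K_s|\leq(\diam K_s)^{n+1}$ and Lemma \ref{basic}(i), this implies
\begin{equation}\label{cone}
\diam K_s\leq Cs^{\frac1{p+1}},\qquad |K_s|\geq c\,s^{\frac{n+1}{p+1}},
\end{equation}
with constants independent of $s\geq1$.

Choose $s_m\to\infty$ so slowly that $s_mT_m\to0$ and that $K^m_s$ satisfies \eqref{cone}, with constants $2C$ and $c/2$, for $1\leq s\leq s_m$. Put $t_m'=T-s_mT_m$. The diameter and volume of $\Omega_{t_m'}$ are comparable to those of $s_m^{1/(p+1)}\Omega_{t_m}$. So $I(t_m')\geq cI(t_m)$, and the sequence $t_m'$ is admissible. It satisfies \eqref{john} with the matrices $c\,s_m^{1/(p+1)}A$, and therefore has the same index $j\geq1$. Its limit satisfies \eqref{cone} for all $0<s\leq1$. This contradicts Proposition \ref{centre}.

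Thus $I$ is bounded, which gives $d\leq C\varrho$ and $|\Omega_t|\geq c\varrho^{n+1}$. In particular $u\leq C\varrho$. Now every sequence $t_m\to T$ is admissible, with $A$ a fixed multiple of $\varrho(t_m)\mathrm{Id}$, and its limits satisfy the hypotheses of Proposition \ref{centre}. So $\min u(\cdot,t_m)/\varrho(t_m)$ cannot tend to zero.
\end{proof}

By Lemma \ref{C0}, there is a constant $N$ such that $u(z,T-N(T-t))-u(z,t)\geq\varrho(t)$ for $t$ close to $T$. The monotonicity of $tF$ and \eqref{speed} then give
\[
c\varrho^{-p}\leq F\leq C\varrho^{-p}.
\]
Hence $\Psi\geq c\varrho$. Proposition \ref{global}, with $\Lambda=C(T-t_1)^{\frac1{p+1}-\gamma}$, gives $\Psi\fb\leq C\varrho^2$ at any time $t_1>t_*$. So $\fb\leq C\varrho$, and then $\kappa_i\leq CE_k\fb^{k-1}\leq C/\varrho$. This proves \eqref{main}.

In the time variable $\tau=-\log\varrho$, the function $\hat u=u/\varrho$ satisfies
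\begin{equation}\label{norm}
\hat u_\tau=\hat u-F(r[\hat u]).
\end{equation}
This equation is uniformly parabolic by \eqref{main}, and concave in $\nabla^2\hat u$ by Lemma \ref{alg}(ii). Krylov's $C^{2,\beta}$ estimate and Schauder theory \cite{Lie} bound all derivatives of $\hat u$, uniformly in $\tau$. Theorem \ref{thmA} is proved. \qed

\subsection{Proof of Theorem \ref{thmB}}
Let $G$ be the symmetry group. It preserves each $M_t$ and so fixes $q$; hence $\hat u$ is $G$-invariant. We recall some standard facts about such actions. The distance $\vartheta$ to a singular orbit identifies $\Sp^n/G$ with an interval $[0,\vartheta_1]$. Along a great circle normal to this orbit, an invariant function is even in $\vartheta$. Near the orbit, $\vartheta\nabla^2\vartheta$ is bounded and its eigenvalues are at least $-C\vartheta$.

The invariant function $v=\hat u_\tau$ solves
\begin{equation}\label{lin}
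v_\tau=a^{ij}\nabla_i\nabla_jv+(\cT+1)v,
\end{equation}
with coefficients evaluated at $r[\hat u]$. Equation \eqref{norm} is real analytic, so its smooth solutions are real analytic in space after the initial time \cite{Fri}. The same then holds for $v$. Fix such a time $\tau_0$. If $v(\cdot,\tau_0)\equiv0$, then $v$ vanishes at all later times. Otherwise $v(\cdot,\tau_0)$ has finitely many zeros in $[0,\vartheta_1]$.

\emph{Step 1: $\hat u$ converges on the singular orbit.} We use Matano's argument \cite{Mat}. Suppose that the values $v(0,\tau_i)$ alternate in sign, where $\tau_0<\tau_1<\dots<\tau_N$. By the maximum principle for \eqref{lin}, every component of $\{v\neq0\}$ in the rectangle $[0,\vartheta_1]\times[\tau_0,\tau_N]$ meets $\{\tau=\tau_0\}$. So each point $(0,\tau_i)$ is joined to this side by a path on which $v\neq0$. Consecutive paths are disjoint, so by the Jordan curve theorem their endpoints occur in increasing order. Hence $v(\cdot,\tau_0)$ has at least $N-1$ zeros, and $N$ is bounded. It follows that $\hat u(0,\tau)$ is eventually monotone, and it converges.

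\emph{Step 2: all limits are stationary.} By Theorem \ref{thmA}, any sequence of time translates of $\hat u$, with translations tending to infinity, has a subsequence converging smoothly to a strictly convex solution $u_\infty$ of \eqref{norm}. By Step 1, $v_\infty=\partial_\tau u_\infty$ vanishes on $\{\vartheta=0\}$.

Suppose that $v_\infty\not\equiv0$. By analyticity and evenness, there is a least $l\geq2$ for which $b(\tau)=\partial_\vartheta^lv_\infty(0,\tau)/l!$ is not identically zero. Then $v_\infty$ and $\partial_\tau v_\infty$ are $O(\vartheta^l)$, while
\[
\nabla^2v_\infty=lb\,\vartheta^{l-2}\big((l-1)\,d\vartheta\otimes d\vartheta+\vartheta\nabla^2\vartheta\big)+O(\vartheta^{l-1}).
\]
At a time when $b\neq0$, this gives $|a^{ij}\nabla_i\nabla_jv_\infty|\geq c\vartheta^{l-2}$ for small $\vartheta$, which contradicts \eqref{lin}.

So $u_\infty$ is the support function of a closed strictly convex hypersurface with $E_k^\alpha=\langle X,\nu\rangle$. For $\alpha\geq1/k$, such a hypersurface is a round sphere, by \cite{GLM} when $k<n$ and by \cite{BCD} when $k=n$. The equation then forces $u_\infty\equiv1$. Therefore $\hat u\to1$ in $C^\infty$.

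\emph{Step 3: the rate.} The function $y=\hat u-1$ satisfies
\[
y_\tau=\frac pn\Delta y+(p+1)y+O\big(\|y\|_{C^2}^2\big).
\]
By interpolation and the bounds on all derivatives, the error is $O(\|y\|_{L^2}^{3/2})$. The linear operator has eigenvalues $p+1$ and $1$ on spherical harmonics of degree $0$ and $1$. Its other eigenvalues are at most $1-p(n+2)/n<0$. Split $y=y_++y_-$ accordingly, and put $J=\|y_-\|_{L^2}^2-\|y_+\|_{L^2}^2$. For large $\tau$,
\[
J'\leq-c\|y\|_{L^2}^2\leq-cJ.
\]
Since $J$ decreases to zero, it is nonnegative and decays exponentially. So does $\int_\tau^\infty\|y\|_{L^2}^2\leq J(\tau)/c$. Interpolation in space and time now gives exponential decay of every $C^l$ norm of $y$. \qed

\end{document}
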